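\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\parskip=\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\zak}{\mathrm{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}

\begin{frontmatter}
\title{Zeros of the Zak transform on general lattices and a converse of the Lyubarskii--Seip theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Gaussian generates a Gabor frame on every separated set of lower Beurling density greater than one. We prove that no other window in the Feichtinger algebra has this property. Every other Schwartz window even fails on a set of density at least three. Every continuous totally positive window other than a Gaussian generates incomplete Gabor systems of arbitrarily large density. The hyperbolic secant fails on lattices of every density, but it generates tight frames on lattices that come from real quadratic fields. The proofs count zeros of sums of Zak type by winding numbers. They also use the Theorem of Hurwitz to show that a non-Gaussian window always has a fractional Fourier transform with a real zero.
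\end{abstract}
\end{frontmatter}

\section*{Introduction}

A window $g\in L^2(\R)$ and a set $\Lambda\subset\R^2$ determine the Gabor system
$$
\G(g,\Lambda)=\{\pi(z)g\mid z\in\Lambda\},\qquad \pi(x,\xi)g(t)=e^{2\pi i\xi t}g(t-x).
$$
It is a frame if $\sum_{z\in\Lambda}|\langle f,\pi(z)g\rangle|^2$ lies between two positive multiples of $\|f\|^2$ for all $f\in L^2(\R)$. We consider separated sets $\Lambda$, whose mutual distances are bounded below, and measure them by the lower Beurling density
$$
D^-(\Lambda)=\liminf_{R\to\infty}\ \inf_{z\in\R^2}R^{-2}\,\#\bigl(\Lambda\cap(z+[0,R]^2)\bigr).
$$
A frame requires $D^-(\Lambda)\ge1$, see \cite{CDH}. By a \emph{Gaussian} we mean a function $Ce^{-at^2+bt}$ with complex parameters, $C\ne0$ and $\Re a>0$. For these windows, Lyubarskii, Seip and Wallst\'en \cite{Lyu,Seip,SW} proved that $D^-(\Lambda)>1$ is necessary and sufficient.

On rectangular lattices, the continuous totally positive (TP) functions behave like Gaussians. Their Zak transform
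$$
\zak_\alpha g(x,\omega)=\sum_{k\in\Z}g(x-k\alpha)e^{2\pi ik\alpha\omega}
$$
has a single zero in each lattice cell. This was shown by Kloos and St\"ockler \cite{KS} for the finite type, by Kloos \cite{Kloos} without Gaussian factor, and by Vinogradov and Ulitskaya \cite{VU} in general. After the partial results in \cite{JS,GS,GRS,Gro23}, de Dios Pont, Gr\"ochenig, Liehr, Shafkulovska and Taylor \cite{DGLST} used this zero to prove that $\G(g,\alpha\Z\times\beta\Z)$ is a frame exactly for $\alpha\beta<1$. For TP functions of Gaussian type and for the hyperbolic secant, density also characterizes the frames on sets $X\times\beta\Z$, see \cite{GRS,BB}. Further irregular frames for particular windows appear in \cite{BS,Gag}.

None of these theorems reaches arbitrary sets $\Lambda$, and one wants to know whether the Lyubarskii--Seip theorem extends to TP functions, or to any other window. To make the question quantitative, we define the \emph{critical density}
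$$
D(g)=\sup\{D^-(\Lambda)\mid \Lambda\text{ is separated and }\G(g,\Lambda)\text{ is not a frame}\}.
$$
Thus $D(g)=1$ says that the Lyubarskii--Seip theorem holds for $g$, and $D(g)=\infty$ says that no density condition is sufficient. We prove the following.
\begin{enumerate}
\item A window in the Feichtinger algebra satisfies $D(g)=1$ if and only if it is a Gaussian (Theorem~\ref{converse}).
\item Every non-Gaussian Schwartz window has $D(g)\ge3$. If $g$ or $\hat g$ fails to decay exponentially, then $D(g)=\infty$. Otherwise the Zak transform of $g$ has at least three zeros per cell on some lattice (Theorem~\ref{three} and Corollary~\ref{gap}).
\item Every continuous non-Gaussian TP function has $D(g)=\infty$. Even completeness fails on separated sets of arbitrarily large density (Theorem~\ref{TPmain}).
\item The hyperbolic secant fails to generate a frame on suitable \emph{lattices} of every density. We also find all lattices on which it generates a tight frame. Their densities are $\sqrt5,\sqrt8,\sqrt{12},\sqrt{13},\ldots$ (Theorem~\ref{sech}).
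\end{enumerate}

Several Zak zeros were used in \cite{Fau} to construct periodic non-frames for Hermite functions, and signed zeros of short-time Fourier transforms were studied in \cite{HKR}. Our task is to force surplus zeros for an arbitrary window.

Section~\ref{Sec:prel} collects the required facts on windows. Sections~\ref{Sec:nodes} and~\ref{Sec:sums} provide the two tools, real zeros of fractional Fourier transforms and a count of zeros by winding numbers. We apply them to general windows in Section~\ref{Sec:crit}. The last two sections treat TP functions and the hyperbolic secant.

\section{Symmetries and totally positive functions}\label{Sec:prel}

We write $\hat g(\omega)=\int g(t)e^{-2\pi it\omega}dt$. Let $W_0$ be the space of continuous functions with $\sum_n\max_{[n,n+1]}|g|<\infty$. The Feichtinger algebra $M^1$ lies between the Schwartz class and $W_0$; its definition is recalled in Section~\ref{Sec:nodes}. Windows are always nonzero.

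Let $\mathcal M$ be the group of unitary operators generated by the time-frequency shifts, the dilations, the multiplications by chirps $e^{i\pi\gamma t^2}$, $\gamma\in\R$, and the Fourier transform. The following facts can be found in \cite{Fol,Gro01}. Each $U\in\mathcal M$ preserves $M^1$, the Schwartz class and the set of Gaussians. Moreover, $U\pi(z)U^{-1}$ is a unimodular multiple of $\pi(Sz)$ for some $S\in SL(2,\R)$. Such maps $S$ preserve separation and $D^-$, so
\begin{equation}\label{inv}
D(Ug)=D(g),\qquad U\in\mathcal M.
\end{equation}
The Zak transforms of $g$ on general lattices of density one are, up to a change of variables, the functions $\zak_1(Ug)$.

If $g=\sum a_nh_n$ is the Hermite expansion, the fractional Fourier transforms
$$
\mathcal F_wg=\sum_{n\ge0}a_nw^nh_n,\qquad |w|=1,
$$
define operators in $\mathcal M$. For $w\ne\pm1$, $\mathcal F_w$ is the Fourier transform composed with chirps, a dilation and a constant. By the Iwasawa decomposition, every $U\in\mathcal M$ is a constant times some $\mathcal F_w$, followed by a dilation, a chirp and a time-frequency shift.

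\begin{theorem}[\cite{Lyu,Seip,SW}]\label{LS}
If $g$ is a Gaussian and $\Lambda$ is separated, then $\G(g,\Lambda)$ is a frame if and only if $D^-(\Lambda)>1$.
\end{theorem}

A non-constant measurable function $g$ is TP if all determinants $\det(g(x_j-y_k))$ with increasing $x_j$ and $y_k$ are non-negative. All our TP functions are integrable. By Schoenberg's theorem \cite{Sch}, they are the functions whose two-sided Laplace transform near the imaginary axis is
\begin{equation}\label{schoenberg}
\int_\R g(t)e^{-\sigma t}dt=Ce^{\gamma\sigma^2-\delta\sigma}\prod_\nu\frac{e^{\sigma/a_\nu}}{1+\sigma/a_\nu},
\end{equation}
with $C>0$, $\gamma\ge0$, $\delta\in\R$, $a_\nu\in\R\setminus\{0\}$ and $0<\gamma+\sum a_\nu^{-2}<\infty$. The empty product gives Gaussians. The only discontinuous case is the one-sided exponential, where $\gamma=0$ and there is exactly one factor.

\begin{theorem}[\cite{KS,Kloos,VU}]\label{onezero}
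If $g$ is a continuous TP function, then $\zak_1g$ has exactly one zero in $[0,1)^2$, and it lies on the line $\omega=\frac12$.
\end{theorem}

We also need the shape of one tail.

\begin{lemma}\label{tail}
Let $g$ be a continuous TP function that is not a Gaussian. After a reflection, if necessary, there are $\rho>0$, $0<a<b$ and a real polynomial $p\ne0$ such that $g$ is absolutely continuous, $|g(t)|+|g'(t)|\le Ce^{-\rho|t|}$ a.e., and
$$
g(t)=p(t)e^{-at}+O(e^{-bt}),\qquad t\to+\infty .
$$
\end{lemma}

\begin{proof}
We may assume that some $a_\nu$ is positive. Let $a$ be the smallest positive one, and choose $b>a$ such that no $a_\nu$ lies in $(a,b]$. In the strip $|\Re\sigma|\le b$, a factor of \eqref{schoenberg} with $|a_\nu|>2b$ is bounded in modulus by its value at $\Re\sigma$. Since $\gamma>0$ or there are at least two factors, \eqref{schoenberg} is $O(|\Im\sigma|^{-2})$ in this strip as $|\Im\sigma|\to\infty$.

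Moving the line of integration in the inversion formula slightly to either side gives the bound for $g$. Moving it to $\Re\sigma=-b$ gives the asymptotic formula, with the residue at $-a$ as main term. Finally, cancelling one denominator $1+\sigma/a$ in \eqref{schoenberg} yields a TP function $g_1$. It obeys the same kind of bound, and $g'=a(g_1-g)$.
\end{proof}

\section{Zeros of fractional Fourier transforms}\label{Sec:nodes}

For $\zeta\in\C$ let
$$
\varphi_\zeta(t)=2^{1/4}e^{-\pi t^2+2\pi t\zeta-\pi\zeta^2/2}=\sum_{n\ge0}\Bigl(\frac{\pi^n}{n!}\Bigr)^{1/2}\zeta^nh_n(t).
$$
The Bargmann transform of $g=\sum a_nh_n$ is the entire function
$$
G(\zeta)=\int_\R g(t)\varphi_\zeta(t)\,dt=\sum_{n\ge0}a_n\Bigl(\frac{\pi^n}{n!}\Bigr)^{1/2}\zeta^n .
$$
The function $G(\zeta)e^{-\pi|\zeta|^2/2}$ is bounded and square-integrable for the area measure $dA$. By definition, $g\in M^1$ if it is integrable. We use the reproducing formula
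$$
G(s)=\int_\C G(\bar\zeta)e^{\pi s\zeta}e^{-\pi|\zeta|^2}dA(\zeta).
$$

\begin{lemma}\label{disc}
For $g\in M^1$, the function
$$
u(t,w)=\int_\C G(\bar\zeta)\varphi_{w\zeta}(t)e^{-\pi|\zeta|^2}dA(\zeta),\qquad t\in\R,\ |w|\le1,
$$
is continuous, and it is holomorphic in $|w|<1$ with Taylor series $\sum a_nh_n(t)w^n$. For $|w|=1$ we have $u(\cdot,w)=\mathcal F_wg$. Moreover,
\begin{equation}\label{limit}
\lim_{t\to\infty}\frac{u(t,s/(2t))}{h_0(t)}=G(s)\qquad\text{locally uniformly in }s\in\C.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\varphi_\zeta(t)|=2^{1/4}e^{-\pi(t-\Re\zeta)^2}e^{\pi|\zeta|^2/2}$, so dominated convergence gives continuity and holomorphy. The Taylor coefficients follow by differentiating under the integral. The boundary values are identified by letting $w$ tend radially to the circle, both pointwise and in $L^2(\R)$. For \eqref{limit}, note that with $w=s/(2t)$
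$$
\varphi_{w\zeta}(t)/h_0(t)=e^{\pi s\zeta-\pi w^2\zeta^2/2}.
$$
As soon as $|w|\le\frac12$, the integrand is $O(e^{\pi|s||\zeta|-3\pi|\zeta|^2/8})$. Dominated convergence and the reproducing formula give the claim.
\end{proof}

The next statement resembles Hudson's theorem \cite{Hud} on positive Wigner distributions, and we borrow his use of Hadamard's factorization. Complex zeros of wave functions, and their motion under $\mathcal F_w$, are studied in \cite{Cerf}.

\begin{theorem}\label{nodes}
If $g\in M^1$ is not a Gaussian, then some fractional Fourier transform of $g$ has a real zero.
\end{theorem}

\begin{proof}
Assume that $u(t,w)\ne0$ for all $t\in\R$ and $|w|=1$. By the Iwasawa decomposition, this assumption is inherited by every $Ug$, $U\in\mathcal M$. The winding number of $u(t,\cdot)$ on the unit circle is continuous in $t$. Hence the number $n_0$ of zeros of $u(t,\cdot)$ in the unit disc is finite and independent of $t$. By \eqref{limit} and the Theorem of Hurwitz, $G$ has at most $n_0$ zeros, counted with multiplicity.

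Hadamard's theorem gives $G=Pe^Q$ with polynomials $P,Q$ and $\deg Q\le2$. Square-integrability forces the coefficient of $\zeta^2$ in $Q$ to have modulus less than $\pi/2$. Then $e^Q$ is the Bargmann transform of a Gaussian. Multiplication by $\zeta$ corresponds to the operator $t-\frac1{2\pi}\frac d{dt}$, so $g$ is a polynomial times a Gaussian. After applying an element of $\mathcal M$, we may assume
$$
g=\sum_{k=0}^na_kh_k,\qquad a_n\ne0.
$$

Now $G$ is a polynomial of degree $n$. The first paragraph, applied to this $g$, shows that for every real $t$ the nonzero polynomial $u(t,w)=\sum_{k\le n}a_kh_k(t)w^k$ has at least $n$ zeros. Its leading coefficient $a_nh_n(t)$ therefore never vanishes. Since $h_n$ has $n$ real zeros, we get $n=0$.
\end{proof}

\section{Zeros of periodic sums}\label{Sec:sums}

Let $v\in W_0$, $s>0$, and let $c=(c_k)_{k\in\Z}$ be an $N$-periodic sequence. We consider the continuous function
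\begin{equation}\label{Fc}
F_c(x,\xi)=\sum_{k\in\Z}c_kv(x-sk)e^{2\pi isk\xi},
\end{equation}
which is $\zak_sv$ for $c\equiv1$. It satisfies
$$
F_c(x+Ns,\xi)=e^{2\pi iNs\xi}F_c(x,\xi),\qquad F_c(x,\xi+\tfrac1s)=F_c(x,\xi).
$$
Zeros are counted modulo the lattice $Ns\Z\times s^{-1}\Z$, whose cell has area $N$. The first lemma is a standard obstruction, and we include its proof.

\begin{lemma}\label{nonframe}
If $c\ne0$ and $F_c$ has $n$ distinct zeros, then $D(v)\ge n/N$.
\end{lemma}

\begin{proof}
Let $(x_i,\xi_i)$ be these zeros and let $\Lambda$ be the union of their $n$ cosets. This set is separated and has density $n/N$. Let $F^R$ be the part of \eqref{Fc} with $|k|\le R$, and for $0<\eps<s$ put
$$
f=\eps^{-1/2}\sum_{|k|\le R}\overline{c_k}\,\chi_{[-sk,-sk+\eps]} .
$$
Then $\|f\|^2=\sum_{|k|\le R}|c_k|^2$ grows linearly in $R$. Parseval's identity gives
$$
\sum_{l\in\Z}\bigl|\langle f,\pi(-x,-\xi-\tfrac ls)v\rangle\bigr|^2=\frac s\eps\int_0^\eps|F^R(x+t,\xi)|^2dt .
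$$
As $\eps\to0$, the frame sum of $f$ over $-\Lambda$ therefore tends to
\begin{equation}\label{framesum}
s\sum_{i=1}^n\ \sum_{x\in x_i+Ns\Z}|F^R(x,\xi_i)|^2 .
\end{equation}
For $|x|\le sR$ we replace $F^R$ by $F^R-F_c$, since $F_c(x,\xi_i)=0$. Then only pairs $(x,k)$ occur for which exactly one of $|x|\le sR$ and $|k|\le R$ holds. Among them, $x-sk=x_i+sd$ happens at most $C\min\{|d|+1,R\}$ times for each $d\in\Z$. The sequence $v(x_i+sd)$ is summable and $F^R$ is uniformly bounded, so \eqref{framesum} is $o(R)$. Hence $\G(v,-\Lambda)$ has no lower frame bound.
\end{proof}

If $F_c(x,\cdot)$ has no zero, let $m(x)$ be its winding number over $[0,1/s]$. Then $m(x+Ns)=m(x)+N$. We say that the index $k$ \emph{dominates} at $x$ if
$$
|c_kv(x-sk)|>\sum_{j\ne k}|c_jv(x-sj)| .
$$
In this case $m(x)=k$. Every decrease of $m$ produces surplus zeros. The extraction of roots in the next proof is an old device, see \cite{Rado}.

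\begin{lemma}\label{count}
Suppose that $m$ is defined at $x_0<x_1<\dots<x_r=x_0+Ns$, and let $V=\sum_{j=1}^r|m(x_j)-m(x_{j-1})|$. Then
$$
D(v)\ge\min\{V/N,\,N\}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{nonframe}, we may assume that $F_c$ has finitely many zeros. Suppose first that one of them, $(x,\xi)$, is a zero of $F_d$ for every $N$-periodic $d$. Translating and modulating $d$ shows that the same holds for the $N^2$ points $(x+js,\xi+l/(Ns))$, $0\le j,l<N$. Then $D(v)\ge N$.

Otherwise there is an $N$-periodic $d$ such that $F_d$ vanishes at none of the zeros of $F_c$. The indices of the zeros with $x_{j-1}<x<x_j$ add up to $m(x_j)-m(x_{j-1})$. So the absolute values of all indices add up to at least $V$.

Let $z$ be a zero of index $\iota\ne0$. On a small closed disc around $z$, the quotient $F_c/F_d$ is continuous, vanishes only at $z$, and has winding number $\iota$. Hence it has a continuous $|\iota|$-th root $\phi$ on the punctured disc, which extends continuously by $\phi(z)=0$. This root has winding number $\pm1$ on the boundary, so it attains all values of small modulus. For small $\eps>0$ it attains all $|\iota|$-th roots of $\eps$, necessarily at different points. These points are zeros of $F_{c-\eps d}$. Thus $F_{c-\eps d}$ has at least $V$ distinct zeros, and Lemma~\ref{nonframe} applies.
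\end{proof}

\section{The critical density of a window}\label{Sec:crit}

We first show that the Lyubarskii--Seip property forces the modulus of the window to be totally positive of order two.

\begin{lemma}\label{TP2}
If $v\in W_0$ and $D(v)\le1$, then
\begin{equation}\label{tp2}
|v(y)|\,|v(y+s+h)|\le|v(y+s)|\,|v(y+h)|,\qquad y\in\R,\ s,h>0.
\end{equation}
\end{lemma}

\begin{proof}
If \eqref{tp2} fails, there is $\lambda>0$ with
$$
\lambda|v(y)|>|v(y+s)|,\qquad |v(y+s+h)|>\lambda|v(y+h)| .
$$
Let $c$ be $N$-periodic with $c_0=1$, $c_1=\lambda$ and $c_2=\dots=c_{N-1}=0$. For large $N$, the index $1$ dominates at $x_0=y+s$, and the index $0$ dominates at $x_1=y+s+h$. At $x_0<x_1<x_0+Ns$, the winding numbers are therefore $1,0,N+1$. Lemma~\ref{count} gives $D(v)\ge(N+2)/N>1$.
\end{proof}

We can now prove the converse of Theorem~\ref{LS}.

\begin{theorem}\label{converse}
Let $g\in M^1$. Then $\G(g,\Lambda)$ is a frame for every separated set $\Lambda$ with $D^-(\Lambda)>1$ if and only if $g$ is a Gaussian.
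\end{theorem}

\begin{proof}
Assume $D(g)\le1$, and let $v=Ug$ with $U\in\mathcal M$. By \eqref{inv}, the function $v$ satisfies \eqref{tp2}. Hence $\{v\ne0\}$ is an interval, and the case $s=h$ shows that $\log|v|$ is concave on it. Since $v$ tends to zero at infinity, it decays exponentially. The same applies to $\hat v$, so $v$ is real-analytic. It cannot vanish on a half-line, and the interval $\{v\ne0\}$ must be $\R$. Theorem~\ref{nodes} shows that $g$ is a Gaussian. The other implication is Theorem~\ref{LS}.
\end{proof}

For Schwartz windows we can say more. Slow decay allows the dominating index to jump back and forth many times.

\begin{lemma}\label{decay}
If $v$ is a Schwartz function and $D(v)<\infty$, then $v(t)=O(e^{-\rho|t|})$ for some $\rho>0$.
\end{lemma}

\begin{proof}
Suppose that $v$ does not decay exponentially. After a translation and a scaling, $|v(0)|=1$. Fix an integer $K\ge2$. We will show that $D(v)\ge K/10$.

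\emph{Constants.} There is $B=B(K)\ge1$ with the following property. Given $a_{ij}\ge0$, $1\le i,j\le K$, one can find $\kappa\ge1$ with $\kappa^K\le B$ such that, for each $i$, any two nonzero terms of $(\kappa^ja_{ij})_j$ differ by a factor of at least $4K$. Indeed, each of the fewer than $K^3$ conditions excludes for $\log\kappa$ an interval of length at most $2\log4K$.

Put $\Gamma=12KB$. Choose $\ell>0$ with $|v(t)|\le1/(4K\Gamma)$ for $|t|\ge\ell$, and put $h=(2K+1)\ell$. Choose $p$ so large that $8KB\sum_{k\ge1}(3k)^{-p}\le\frac14$.

\emph{A point of slow decay.} Let $\Psi(r)=\max_{|t|\ge r}|t|^p|v(t)|>0$. Since $v$ does not decay exponentially, there are arbitrarily large $r$ with $\Psi(r-h)\le2\Psi(r)$. Let $\Psi(r)$ be attained at $R$, and put $\mu=|v(R)|$. Then
\begin{equation}\label{peak}
|v(t)|\le2|R/t|^p\mu\qquad\text{for }|t|\ge|R|-h .
\end{equation}
We take $r$ so large that $|R|\ge4h$, $\Gamma\mu\le1$, and the right side of \eqref{peak} is at most $3\mu$.

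\emph{The masses.} For $1\le j\le K$ let
$$
y_j=2j\ell,\qquad x_j=R+y_j,\qquad x_j'=x_j+\ell .
$$
Choose $\kappa$ for $a_{ij}=|v(x_i-y_j)|$. Place the strong mass $\kappa^j$ at $y_j$ and the weak mass $\Gamma\mu$ at $x_j'$, and repeat this configuration with period $P=5|R|$. A mass $M$ at $y$ contributes $M|v(x-y)|$ at $x$. The $k$-th copy has distance at least $3|kR|$ from the points $x_i,x_i'$. By \eqref{peak}, all copies with $k\ne0$ together contribute at most $\mu/4$ there.

At $x_i$, the largest strong contribution $\mu_i$ is at least $\kappa^i|v(R)|\ge\mu$. The other strong masses contribute at most $\mu_i/4$, and the weak masses at most $\mu/4$. So a strong mass dominates at $x_i$. At $x_i'$, the weak mass located there contributes $\Gamma\mu$. The strong masses contribute at most $3KB\mu=\Gamma\mu/4$, and the other weak masses at most $\mu/4$. So this weak mass dominates at $x_i'$.

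These strict inequalities persist if we move all masses to the nearest points of $s\Z$, where $s=P/N$ and $N\ge K$ is large. We obtain a sum \eqref{Fc}. Along $x_1<x_1'<\dots<x_K<x_K'$, its dominating index jumps $2K-1$ times by at least $|R|/(2s)=N/10$. Lemma~\ref{count} gives $D(v)\ge K/10$.
\end{proof}

In the remaining case, a real zero from Theorem~\ref{nodes} creates two extra zeros of a Zak transform. So the one-zero property of Theorem~\ref{onezero}, required on all lattices, singles out the Gaussians in this class.

\begin{theorem}\label{three}
Let $g$ be a Schwartz function such that $g$ and $\hat g$ decay exponentially. If $g$ is not a Gaussian, then there is $U\in\mathcal M$ such that $\zak_1(Ug)$ has at least three zeros in $[0,1)^2$.
\end{theorem}

\begin{proof}
By Theorem~\ref{nodes}, some $v=\mathcal F_wg$ vanishes at a point $t_0$. The function $v$ is real-analytic, by the decay of $g$ if $w\ne\pm1$ and by the decay of $\hat g$ otherwise. Choose $t_1<t_0<t_2$ with $v(t_1)v(t_2)\ne0$, and put
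$$
b(y)=|v(t_0+y)|+|v(t_0-y)| .
$$
There are arbitrarily large $\alpha$ with
\begin{equation}\label{first}
b(\alpha)>\sum_{k\ge2}b(k\alpha).
\end{equation}
Otherwise $M=\sup_{y\ge y_0}y^2b(y)$ would satisfy $M\le(\pi^2/6-1)M$ for some $y_0$, and $v$ would have compact support. Fix $\alpha>t_2-t_1$ with \eqref{first} and with
\begin{equation}\label{sides}
|v(t_i)|>\sum_{k\ne0}|v(t_i-\alpha k)|,\qquad i=1,2.
\end{equation}
For $|q|=1$ and $\omega\in\R/\Z$ define
$$
H_q(t,\omega)=\sum_{k\in\Z}v(t-\alpha k)\,q^{k^2}e^{2\pi ik\omega}.
$$
If $q=e^{i\pi\gamma\alpha^2}$ and $v_\gamma(t)=e^{i\pi\gamma t^2}v(t)$, then
$$
\zak_\alpha v_\gamma(t,\omega)=e^{i\pi\gamma t^2}H_q(t,\alpha\omega-\gamma\alpha t).
$$
A dilation reduces $\zak_\alpha$ to $\zak_1$. It therefore suffices to find $q$ such that $H_q$ has three zeros with $t_1<t<t_1+\alpha$.

By \eqref{sides}, the winding number of $H_q(t,\cdot)$ is $0$ at $t_1$ and $t_2$, and it is $1$ at $t_1+\alpha$. So for every $q$ there is a zero with $t_2<t<t_1+\alpha$.

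Suppose that for every $q$ the annulus $A=[t_1,t_2]\times\R/\Z$ contains at most one zero. Both boundary circles have winding number $0$. Hence $H_q$ has a continuous logarithm on the connected set $A\setminus\{H_q=0\}$. By \eqref{sides} we can normalize it on $t=t_1$ to be a fixed value of $\log v(t_1)$ plus the principal logarithm of $H_q/v(t_1)$.

Choose $\omega_0$ such that the terms $k=\pm1$ of $H_q(t_0,\omega_0)$ have the same argument. Their sum is $q$ times a constant of modulus $b(\alpha)$, and the term $k=0$ vanishes. By \eqref{first}, the function $q\mapsto H_q(t_0,\omega_0)$ has no zero and has winding number $1$.

On the other hand, the value of our logarithm at $(t_0,\omega_0)$ is continuous in $q$. Indeed, a path in $A$ from $(t_1,\omega_0)$ to $(t_0,\omega_0)$ that avoids the zero of $H_q$ also avoids the zeros for nearby $q$. So the winding number is $0$, a contradiction. Hence some $H_q$ has two zeros in $A$.
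\end{proof}

\begin{corollary}\label{gap}
A Schwartz window $g$ is either a Gaussian, with $D(g)=1$, or satisfies $D(g)\ge3$. If $g$ or $\hat g$ does not decay exponentially, then $D(g)=\infty$.
\end{corollary}

\begin{proof}
The second claim follows from Lemma~\ref{decay} and \eqref{inv}. In the remaining case, combine Theorem~\ref{three} with Lemma~\ref{nonframe} for $N=1$.
\end{proof}

\section{Gabor systems of totally positive functions}\label{Sec:TP}

Many TP functions decay exponentially together with their Fourier transforms, and for them Corollary~\ref{gap} only gives $D(g)\ge3$. The exponential tail in Lemma~\ref{tail} yields much more. A finite combination of shifts can cancel it along many horizontal lines at once. A small multiple of the Zak transform then turns each line into a row of stable zeros. For the finite type, the conclusion below can also be read off from the compactly supported exponential B-splines in the span of the shifts of $g$.

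\begin{theorem}\label{TPmain}
Let $g$ be a continuous TP function that is not a Gaussian. For every $D_0>0$ there is a separated set $\Lambda$ with $D^-(\Lambda)>D_0$ such that $\G(g,\Lambda)$ is not complete in $L^2(\R)$.
\end{theorem}

\begin{proof}
We use the notation of Lemma~\ref{tail} and write $\zak=\zak_1$. Let $\deg p=r-1$ and fix $a<a_1<b_1<b$. Let $n$ be a positive multiple of $12$ and let $L$ be large. Implied constants may depend on $g$ and $n$, but not on $L$.

\emph{Step 1. Cancelling the tail.} Define
$$
A(x,\xi)=\sum_{j=0}^r\binom rj(-1)^je^{-ajn}g(x-jn)e^{2\pi ijn\xi}.
$$
Let $Ep(x)=p(x-n)$ and $\zeta=e^{2\pi in\xi}$. For large $x$, Lemma~\ref{tail} gives
$$
A(x,\xi)=e^{-ax}(1-\zeta E)^rp(x)+O(e^{-bx}).
$$
We expand the power using $1-\zeta E=(1-E)+(1-\zeta)E$. Here $(1-E)^rp=0$, and $(1-E)^{r-1}p$ is a nonzero real constant. For $\xi=l/n+\eta$ with $l\in\Z$ and $|\eta|\le1$, we obtain
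\begin{equation}\label{Aexp}
A(x,\xi)=-i\beta\eta\,e^{-ax}+O(\eta^2x^re^{-ax})+O(e^{-bx}),
\end{equation}
where $\beta\in\R\setminus\{0\}$ depends only on $g$ and $n$.

Put $\delta=e^{-L}$, $X=[L/b_1,L/a_1]$ and $P=\lceil L/a_1+2L/\rho\rceil$, and define
$$
F(x,\xi)=\sum_{k\in\Z}A(x-kP,\xi)e^{2\pi ikP\xi}+\delta\,\zak g(x,\xi).
$$
This is a sum \eqref{Fc} with $v=g$, $s=1$ and a $P$-periodic sequence $c$. For $x\in X$, the terms with $k\ne0$ add up to $O(\delta^2)$, and $e^{-bx}=o(\delta)$ as $L\to\infty$.

\emph{Step 2. Stable zeros.} By Theorem~\ref{onezero},
$$
\tau=\min\{|\zak g(0,\xi)|\mid\tfrac14\le\xi\le\tfrac13\}>0 .
$$
Fix $l$ with $\frac14\le l/n\le\frac13$ and a block $\{4j,\dots,4j+3\}\subset X$. For integers $x$ we have $\zak g(x,l/n)=e^{2\pi ixl/n}\zak g(0,l/n)$. The arguments of the four values on the block leave no gap on the circle larger than $2\pi/3$. So the block contains points $x',x''$ with
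$$
\Re\zak g(x',l/n)\ge\tau/2,\qquad\Re\zak g(x'',l/n)\le-\tau/2 .
$$
Let $Q_{j,l}$ be the rectangle of points $(x,l/n+\eta)$ with $x$ between $x'$ and $x''$ and
$$
|\eta|\le\eta_j:=|\beta|^{-1}(\|\zak g\|_\infty+2)\,\delta e^{a(4j+3)} .
$$
We have $\eta_j=O(e^{-(1-a/a_1)L})$. On $Q_{j,l}$, the quantity $\eta e^{-ax}/\delta$ is bounded, and $\zak g(x,l/n+\eta)-\zak g(x,l/n)=O(L\eta_j)$. Together with \eqref{Aexp}, this gives
$$
\frac{F(x,l/n+\eta)}{\delta}=-i\,\frac{\beta\eta e^{-ax}}{\delta}+\zak g(x,l/n)+o(1),\qquad L\to\infty,
$$
uniformly on all these rectangles.

For large $L$, the real part of $F/\delta$ has opposite signs on the two vertical sides of $Q_{j,l}$, with modulus at least $\tau/4$. Its imaginary part has opposite signs on the two horizontal sides, with modulus at least $1$. By the Poincar\'e--Miranda theorem, every continuous $\widetilde F$ on $\R^2$ with
\begin{equation}\label{close}
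\|\widetilde F-F\|_\infty<\delta\min\{\tau/4,1\}
\end{equation}
has a zero in $Q_{j,l}$. By the quasi-periodicity of $F$, it also has a zero in each translate of $Q_{j,l}$ by $P\Z\times\Z$.

For large $L$, all these rectangles have mutual distance at least $1/(2n)$. A cell of area $P$ contains at least $\frac n{12}(|X|/4-2)$ of them. Choosing one zero in each rectangle gives a separated set $\Lambda$ with
$$
D^-(\Lambda)\ge\frac n{12}\cdot\frac{|X|/4-2}{P}.
$$
As $L\to\infty$, the right side tends to $n(1/a_1-1/b_1)/(48(1/a_1+2/\rho))$. We fix first $n$ and then $L$ so that it exceeds $D_0$.

\emph{Step 3. A square-integrable annihilator.} For small $\eps>0$ put
$$
f(t)=\sum_{k\in\Z}c_ke^{-\eps|k|}\,e^{-(t-k)/\eps}\chi_{(k,\infty)}(t)\ \in L^2(\R),
$$
and let $Tf(x,\xi)=\int f(t)g(x-t)e^{2\pi it\xi}dt$. With $\lambda=1/\eps-2\pi i\xi$, integration by parts and Lemma~\ref{tail} give
$$
\lambda\int_0^\infty e^{-\lambda t}g(y-t)\,dt=g(y)-\int_0^\infty e^{-\lambda t}g'(y-t)\,dt=g(y)+O(\eps e^{-\rho|y|}),
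$$
uniformly in $\xi$. Also $|e^{\eps(|x|-|k|)}-1|\le\eps|x-k|e^{\eps|x-k|}$. Summing over $k$, we find
$$
\widetilde F(x,\xi):=\lambda\,e^{\eps|x|}\,Tf(x,\xi)=F(x,\xi)+O(\eps)
$$
uniformly on $\R^2$. For small $\eps$ this implies \eqref{close}, and in particular $f\ne0$. Hence $Tf$ vanishes on a set $\Lambda$ as in Step~2. Since $Tf(z)=\langle\pi(-z)g,\overline{f(-\,\cdot)}\rangle$, the system $\G(g,-\Lambda)$ is not complete.
\end{proof}

\section{The hyperbolic secant on general lattices}

The sets in Theorem~\ref{TPmain} are irregular. For the best known TP function of infinite type, even lattices show both extremes.

\begin{theorem}\label{sech}
Let $g(t)=1/\cosh\pi t$.
\begin{itemize}
\item[a)] For no $\alpha>0$ is $\G(g,\Lambda_\alpha)$ a frame, where
$$
\Lambda_\alpha=\{(\alpha k,\sqrt7\,l-\alpha k)\mid k,l\in\Z\}.
$$
The densities $1/(\alpha\sqrt7)$ of these lattices take every positive value.
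\item[b)] Let $\Lambda$ be a lattice of density $d$. Then $\G(g,\Lambda)$ is a tight frame if and only if $d^2x\xi$ is a nonzero integer for every $(x,\xi)\in\Lambda\setminus\{0\}$. Such lattices exist if and only if $d=\sqrt\Delta$, where $\Delta$ is a positive non-square integer congruent to $0$ or $1$ modulo $4$.
\end{itemize}
\end{theorem}

\begin{proof}
a) We use Ramanujan's evaluation \cite{Ram}
\begin{equation}\label{ram}
I(y):=\int_\R\frac{e^{i\pi t^2-2\pi iyt}}{\cosh\pi t}\,dt=\frac{e^{-i\pi/4}+ie^{-i\pi y^2}}{\cosh\pi y}.
\end{equation}
To verify it, rotate the line of integration to $e^{i\pi/4}\R$, which makes $I$ entire. The Fresnel integral gives $I(y)+I(y+i)=2ie^{\pi y-i\pi y^2}$. Shifting the line by $-i$, across the pole $-i/2$, gives $I(y)-e^{-2\pi y}I(y+i)=2e^{-i\pi/4-\pi y}$. Eliminating $I(y+i)$ yields \eqref{ram}.

Thus $I(y)=0$ whenever $4y^2$ is an integer congruent to $7$ modulo $8$. Odd squares are congruent to $1$ modulo $8$, so $I$ vanishes on the whole progression $\sqrt7(\Z+\frac12)$.

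Multiplication by $e^{i\pi t^2}$, followed by the Fourier transform, maps $\G(g,\Lambda_\alpha)$ to $\G(I,\sqrt7\Z\times\alpha\Z)$, up to unimodular factors. If this were a frame, then $\sum_k|I(y-\sqrt7k)|^2$ would be bounded below a.e., see \cite{Dau}. But this sum is continuous and vanishes at $y=\sqrt7/2$.

b) We have $g(t)g(t-x)=(\tanh\pi t-\tanh\pi(t-x))/\sinh\pi x$, and the Fourier transform of $g^2$ is $2\xi/\sinh\pi\xi$. This gives the classical formula
$$
\langle g,\pi(x,\xi)g\rangle=e^{-i\pi x\xi}\,\frac{2\sin\pi x\xi}{\sinh\pi x\,\sinh\pi\xi},
$$
extended continuously to the axes, where it has no zeros. So $\langle g,\pi(x,\xi)g\rangle=0$ if and only if $x\xi\in\Z\setminus\{0\}$.

The adjoint lattice of $\Lambda$ is $d\Lambda$, and it has covolume $d$. By the Wexler--Raz relations \cite{FK}, $\G(g,\Lambda)$ is a tight frame if and only if $g$ is orthogonal to $\pi(z)g$ for all $z\in d\Lambda\setminus\{0\}$. This is the stated condition.

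In a basis of $d\Lambda$, the product $x\xi$ is a binary quadratic form of discriminant $d^2$. The condition says that this form is integral and does not represent zero. Hence $d^2$ is a non-square integer congruent to $0$ or $1$ modulo $4$. Conversely, for such a $\Delta$ put $\theta_\pm=(\Delta\pm\sqrt\Delta)/2$. The lattice
$$
\Delta^{-1/2}\{(k+l\theta_+,\,k+l\theta_-)\mid k,l\in\Z\}
$$
has density $\sqrt\Delta$, and $(k+l\theta_+)(k+l\theta_-)$ is a nonzero integer for $(k,l)\ne(0,0)$.
\end{proof}

We do not know whether the constant $3$ in Corollary~\ref{gap} is optimal, or whether the corollary holds in all of $M^1$. Theorem~\ref{sech} does not determine all lattices on which the hyperbolic secant generates a frame. It does show that the density alone cannot decide this, since each density $\sqrt\Delta$ carries both a tight frame and a non-frame.

\end{document}
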